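\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}

\title{Kapustin--Witten equations and $\PU(2,1)$-monopoles\\ on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

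\begin{document}
\maketitle

\begin{abstract}
On a closed four-manifold without 1-handles, I find in every conformal class a metric that carries no $\Z/2$ harmonic 1-form and for which the Kapustin--Witten moduli spaces are Uhlenbeck compact for all structure groups.
The $\PU(2,1)$-reduction of these equations is a Seiberg--Witten system with two spinors.
This is used to prove that every symplectic four-manifold with $b^+>1$ carries either a solution of controlled energy or a $\Z/2$ harmonic 1-form, which yields solutions on many non-K\"ahler manifolds.
\end{abstract}

\section{Introduction}

Gauge theories with a complexified structure group have a source of non-compactness unknown in Yang--Mills theory: the Higgs field may grow without bound. This is the main obstacle to counting their solutions, and hence also to proving that solutions exist.

Let $X$ be a closed connected oriented Riemannian four-manifold, $G$ a compact Lie group with an invariant scalar product on its Lie algebra, and $P\to X$ a principal $G$-bundle. The Kapustin--Witten equations~\cite{KW} at the parameter $t=0$ ask for a connection $a$ and $\phi\in\Omega^1(\mathrm{ad}\,P)$ such that
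\begin{equation}\label{Eq_KW}
\bigl(F_a-\tfrac12[\phi\wedge\phi]\bigr)^+=0,\qquad d_a^-\phi=0,\qquad d_a^*\phi=0.
\end{equation}
Unmarked norms are $L^2$-norms throughout. The number $\kappa(P):=\|F_a^-\|^2-\|F_a^+\|^2$ depends on $P$ only, and for a solution it is the energy $\|F_{a+i\phi}\|^2$. Thus solutions with $\kappa=0$ are flat complex connections, while those with $\phi=0$ are instantons.

For $G=\mathrm{SO}(3)$, Taubes~\cite{Tau13} proved that a sequence of solutions with $\|\phi\|\to\infty$ yields a $\Z/2$ harmonic 1-form after rescaling. I use the following weak form of this notion, which includes the objects of~\cite{Tau13}.

\begin{defn}\label{Def_Z2}
A section $v$ of $T^*X/\pm1$ is a \emph{two-valued 1-form} if $v\otimes v/|v|$, extended by zero, is of class $W^{1,2}$. It is a \emph{$\Z/2$ harmonic 1-form} if $v\not\equiv0$ and $dv=0=d^*v$ almost everywhere; see Section~\ref{Sect_Basic} for the meaning of the derivatives.
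\end{defn}

Such forms do not exist if $\Ric>0$. On a K\"ahler surface, \eqref{Eq_KW} reduces to Simpson's equations~\cite{Sim,Tan}, so that compactness and existence become algebraic questions. As far as I know, both questions have remained open away from these two settings and their small perturbations. General criteria for the existence of $\Z/2$ harmonic 1-forms are also lacking, cf.~\cite{HP}.

Any answer must restrict both the manifold and the metric. A non-compact representation variety forces non-compactness for every metric~\cite{Hay,HWZ}. Moreover, Chen and He~\cite{CH} have recently found metrics with $\Z/2$ harmonic 1-forms on all closed oriented three-manifolds, including the sphere.

\begin{thm}\label{Thm_Compact}
Assume that $X$ has a handle decomposition without 1-handles. Then every conformal class on $X$ contains a metric $g$ with the following properties, which persist under $C^2$-small changes of $g$.
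\begin{enumerate}[(i)]
\item There is no $\Z/2$ harmonic 1-form.
\item There is a constant $C=C(X,g)$ such that, for all $G$ and $P$, every solution of~\eqref{Eq_KW} satisfies
\[
\sup|\phi|^2+\|\nabla_a\phi\|^2+\|F_a\|^2\le C\kappa(P).
\]
\item Every sequence of solutions on $P$ has a subsequence converging, up to gauge and away from finitely many points, to a solution on a bundle $P'$ with $\kappa(P')\le\kappa(P)$.
\end{enumerate}
\end{thm}

The hypothesis implies $\pi_1(X)=1$. The converse is Problem~4.18 of Kirby's list, see~\cite{Yas}, so the theorem does not claim to cover all simply connected manifolds.

I now turn to existence. Let $V$ be a Hermitian bundle of rank $2$. For a unitary connection $A$ on $V$ and $b\in\Omega^1(V)$ put
\[
\mu(b):=(b\wedge b^*)^+\in\Omega^+(\fu(V)),\qquad D_Ab:=(d_A^*b,\sqrt2\,d_A^-b).
\]
I call $(A,b)$ a \emph{$\PU(2,1)$-monopole} if
\begin{equation}\label{Eq_Mon}
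D_Ab=0\qquad\text{and}\qquad F_A^++\mu(b)+\tr\mu(b)=0,
\end{equation}
where scalar forms act as multiples of the identity. By Lemma~\ref{Lem_Real} below, a monopole is a solution of~\eqref{Eq_KW} for $G=\PU(3)$ with
\begin{equation}\label{Eq_Kappa}
\kappa=\tfrac{8\pi^2}{3}\bigl(3c_2(V)-c_1(V)^2\bigr).
\end{equation}

\begin{thm}\label{Thm_Exist}
Let $(X,\omega)$ be a closed symplectic four-manifold with $b^+>1$, and let $g$ be conformal to a metric compatible with $\omega$. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item $(X,g)$ carries a $\Z/2$ harmonic 1-form;
\item there is a $\PU(2,1)$-monopole on a bundle $V$ with $c_1(V)=c_1(X)$ and $c_2(V)\le c_2(X)$.
\end{enumerate}
\end{thm}

\begin{corollary}\label{Cor_Exist}
If in addition $X$ has a handle decomposition without 1-handles and $c_1(X)\cdot[\omega]\neq0$, then for some metric \eqref{Eq_KW} has a solution with $G=\PU(3)$, $\phi\ne0$, and $0<\kappa\le\frac{8\pi^2}{3}(3c_2(X)-c_1(X)^2)$.
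\end{corollary}

This applies to manifolds with no K\"ahler structure, for instance to knot surgeries $E(n)_K$ for many fibered knots $K$~\cite{FS,LY}.

Since $\kappa\ge 0$ for any solution, Theorem~\ref{Thm_Exist} has another consequence. If $b^+>1$ and $c_1(X)^2>3c_2(X)$, then every metric as in that theorem carries a $\Z/2$ harmonic 1-form. This has content when $b_1=0$. It does not settle the symplectic Bogomolov--Miyaoka--Yau conjecture; see~\cite{FHP} for its status and~\cite{FL} for the approach of Feehan and Leness through a different monopole equation.

\medskip

The idea behind Theorem~\ref{Thm_Exist} comes from Haydys~\cite{Hay}. He observed that the Seiberg--Witten equations with two spinors, twisted by the spinor bundle itself, describe flat $\mathrm{PSL}(2,\mathbb R)$-connections. Here $\mathrm{PSL}(2,\mathbb R)=\PU(1,1)$ is replaced by $\PU(2,1)$ and the dimension is raised by one. Then \eqref{Eq_Mon} is a $\mathrm U(2)$ Seiberg--Witten system with two spinors twisted by $S^-$, and it can be treated by the large perturbation of Taubes~\cite{Tau94}. The distinguished solution of the perturbed system is a non-integrable analogue of Simpson's Higgs bundle $\Omega^1\oplus\mathcal O$~\cite{Sim}. The proof of Theorem~\ref{Thm_Compact} rests on Witten's deformation of the de Rham complex~\cite{Wit}.

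\section{Basic constructions}\label{Sect_Basic}

Let $b$ be a 1-form with values in a Euclidean bundle carrying a metric connection with curvature $F$. In an orthonormal frame put $\langle F;b\rangle:=\sum_{j,k}\langle F_{jk}b_j,b_k\rangle$. The Bochner formula and Stokes' theorem give
\begin{align}
\|db\|^2+\|d^*b\|^2&=\int_X|\nabla b|^2+\Ric(b,b)+\langle F;b\rangle,\label{Eq_Bochner}\\
\|d^+b\|^2-\|d^-b\|^2&=\int_X\langle F^-;b\rangle-\langle F^+;b\rangle.\label{Eq_Stokes}
\end{align}
Under the identification $T^*_\C X=S^+\otimes S^-$, the operator $D=(d^*,\sqrt2\,d^-)$ is the Dirac operator on $S^+$ twisted by $S^-$. Subtracting~\eqref{Eq_Stokes} from~\eqref{Eq_Bochner} yields its Weitzenb\"ock formula
\begin{equation}\label{Eq_Weitz}
\|Db\|^2=\int_X|\nabla b|^2+\Ric(b,b)+2\langle F^+;b\rangle.
\end{equation}
Fix $p>4$. By approximation these identities hold for connections and forms of class $W^{1,p}$.

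The next lemma is well known, cf.~\cite{GU}.

\begin{lem}\label{Lem_Energy}
Put $q=\frac12[\phi\wedge\phi]$ and $R=F_a-q$. A solution of~\eqref{Eq_KW} satisfies $\|R\|^2+\|d_a\phi\|^2=\kappa(P)$.
\end{lem}
\begin{proof}
We have $\langle F_a;\phi\rangle=2\langle F_a,q\rangle$, and $|q^+|=|q^-|$ by the Jacobi identity. Hence \eqref{Eq_Stokes} gives
\[
\|R^-\|^2-\|R^+\|^2=\kappa(P)-\|d_a^+\phi\|^2+\|d_a^-\phi\|^2.\qedhere
\]
\end{proof}

On spaces of skew-Hermitian matrices I use the scalar product $-\tr(\xi\eta)$. For $b\in\Omega^1(V)$ one then has $\langle F_A;b\rangle=-\langle F_A,b\wedge b^*\rangle$. Abbreviate
\[
R^+(A,b):=F_A^++\mu(b)+\tr\mu(b).
\]
With this notation,
\begin{equation}\label{Eq_Sign}
\langle F_A^+;b\rangle=|\mu(b)|^2+|\tr\mu(b)|^2-\langle R^+(A,b),\mu(b)\rangle.
\end{equation}

\begin{lem}\label{Lem_Real}
Let $P$ be the $\PU(3)$-bundle of $V\oplus\C$, let $a$ be induced by $A$, and let $i\phi=\left(\begin{smallmatrix}0&b\\ b^*&0\end{smallmatrix}\right)$. Then $(a,\phi)$ solves~\eqref{Eq_KW} if and only if $(A,b)$ solves~\eqref{Eq_Mon}. Moreover, $\kappa(P)$ is given by~\eqref{Eq_Kappa}.
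\end{lem}
\begin{proof}
The connection $\left(\begin{smallmatrix}A&b\\ b^*&0\end{smallmatrix}\right)$ preserves a Hermitian form of signature $(2,1)$. Since $b^*\wedge b=-\tr(b\wedge b^*)$, its curvature modulo the centre is
\[
\begin{pmatrix}F_A+b\wedge b^*+\tr(b\wedge b^*)&d_Ab\\ (d_Ab)^*&0\end{pmatrix}.
\]
This proves the first claim. The second is the Chern--Weil formula for $\int\tr(F_A\wedge F_A)-\frac13\tr F_A\wedge\tr F_A$.
\end{proof}

Let me now explain Definition~\ref{Def_Z2}. The map $v\mapsto U=v\otimes v/|v|$ is a double covering from the non-zero covectors onto a smooth cone in $\mathrm{Sym}^2T^*X$. At almost every point where $U\ne0$, the derivative $\nabla U$ is tangent to this cone. It therefore determines $\nabla v$, the pair $(v,\nabla v)$ being defined up to a common sign. On $\{v=0\}$ put $\nabla v=0$. Then $\nabla v\in L^2$, and the chain rule applies to even expressions such as $|v|$ and $v\otimes v$.

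\begin{lem}\label{Lem_TwoValued}
Identities~\eqref{Eq_Bochner} and~\eqref{Eq_Stokes} hold for two-valued 1-forms, with $F=0$.
\end{lem}
\begin{proof}
These identities express the vanishing of $\int\mathrm{div}(\nabla_vv-v\,\mathrm{div}\,v)$ and of $\int d(v\wedge dv)$. In local coordinates, both divergences are computed from the chain rule and the relation
\begin{equation}\label{Eq_Null}
d(v_k\,dv_l)=dv_k\wedge dv_l.
\end{equation}
So it suffices to prove~\eqref{Eq_Null} in the sense of distributions, in a Euclidean chart.

The form $v_k\,dv_l$ is even, hence descends to the cone. Extend it to a smooth 1-form $\theta$ on $\mathrm{Sym}^2\setminus\{0\}$, homogeneous of degree~$2$. Multiplying $\theta$ by a standard cutoff vanishing on the ball of radius $\varepsilon$, we obtain smooth forms $\theta_\varepsilon$ with $d\theta_\varepsilon$ bounded uniformly in $\varepsilon$. Approximating $U$ by smooth maps in $W^{1,2}$ gives $d(U^*\theta_\varepsilon)=U^*d\theta_\varepsilon$. Since $\nabla U=0$ almost everywhere on $\{U=0\}$, dominated convergence yields~\eqref{Eq_Null} as $\varepsilon\to0$.
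\end{proof}

\section{A priori estimates}\label{Sect_Estimates}

The first two statements of this section hold for any metric.

\begin{lem}\label{Lem_Sup}
If $|Db|\le m$ and $\langle F^+;b\rangle\ge-m^2$ pointwise, then $\sup|b|\le C(m+\|b\|)$, where $C$ depends on $(X,g)$ only.
\end{lem}
\begin{proof}
We may assume $m>0$. Put $w=(m^2+|b|^2)^{1/2}$ and $f=w^s$ with $s\ge0$, and apply~\eqref{Eq_Weitz} to $fb$. The terms $|df|^2|b|^2$ on the two sides cancel, and $\langle df,d|b|^2\rangle\ge0$. Hence
\[
\int f^2|\nabla b|^2\le C\int f^2w^2+2\int fm\,|df|\,|b|.
\]
Since $|df||b|\le sf|\nabla b|$ and $|dw|\le|\nabla b|$, this gives $\|dw^{s+1}\|^2\le C(s+1)^4\|w^{s+1}\|^2$. Moser iteration finishes the proof.
\end{proof}

\begin{proposition}\label{Prop_Uhl}
Let $a_n$ be connections on $P$, and let $b_n$ be 1-forms with values in an associated Euclidean bundle, all of class $W^{1,p}$. Assume that $F^+_{a_n}$, $b_n$, and $D_{a_n}b_n$ are bounded in $L^\infty$. Then, after passing to a subsequence, there are a finite set $S$, a pair $(a,b)$ of class $W^{1,p}$ on a bundle $P'\to X$, and isomorphisms $P\cong P'$ over $X\setminus S$, such that:
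\begin{enumerate}[(i)]
\item $(a_n,b_n)\to(a,b)$ weakly in $W^{1,p}_{loc}(X\setminus S)$, hence locally uniformly;
\item $\kappa(P')\le\kappa(P)$, and in the case of equality one can take $S=\varnothing$;
\item if $F^+_{a_n}$ and $D_{a_n}b_n$ converge almost everywhere, their limits are $F_a^+$ and $D_ab$; if also $S=\varnothing$, the convergence is strong in $W^{1,p}$ up to gauge.
\end{enumerate}
\end{proposition}
\begin{proof}
By the Chern--Weil formula, $F_{a_n}$ is bounded in $L^2$. For the connections, (i) and (ii) are then Uhlenbeck's compactness and removable singularity theorems~\cite{Uhl82,Uhl85}, see also~\cite[Sect.\,4.4]{DK}. This version, with $F^+$ merely bounded, is the one used in~\cite{Kro}.

Local elliptic estimates for $D_{a_n}$ give the convergence of $b_n$. The limit $b$ is bounded, and so is $D_ab$ on $X\setminus S$. Thus $D_ab\in L^\infty$ holds weakly across $S$, whence $b\in W^{1,p}$.

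In (iii), bounded convergence almost everywhere implies convergence in $L^p$, which identifies the limits. Strong convergence follows from the elliptic estimate in Coulomb gauge relative to $a$.
\end{proof}

The absence of 1-handles enters through the following estimate. What matters is that it is uniform in the twisting connection.

\begin{proposition}\label{Prop_Witten}
Let $g_0$ be a metric and $f$ a Morse function without critical points of index one. For $N$ large and $h=Nf$ there is $c>0$ such that
\begin{equation}\label{Eq_Witten}
\|du+dh\wedge u\|^2+\|d^*u+u(\nabla h)\|^2\ge\int_Xc|\nabla u|^2+|u|^2+\langle F;u\rangle
\end{equation}
for every 1-form $u$ with values in any Euclidean bundle with any metric connection. The same holds for two-valued $u$, with $F=0$. For fixed $h$, the inequality persists for metrics $C^2$-close to $g_0$.
\end{proposition}
\begin{proof}
The cross terms on the left-hand side add up to
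\[
\langle dh,d|u|^2\rangle-2\sum_{j,k}\partial_jh\,\nabla_k\langle u_j,u_k\rangle.
\]
Integrating by parts and using~\eqref{Eq_Bochner}, or Lemma~\ref{Lem_TwoValued}, we find that the left-hand side equals $Q(u)+\int\langle F;u\rangle$, where
\[
Q(u)=\int|\nabla u|^2+\Ric(u,u)+|dh|^2|u|^2+2\Hess h(u,u)-(\tr\Hess h)|u|^2.
\]
For any vector field $Y$, expanding $\int\bigl|\nabla|u|+N|u|Y\bigr|^2\ge0$ and using Kato's inequality gives
\[
\int|\nabla u|^2\ge\int(N\,\mathrm{div}\,Y-N^2|Y|^2)|u|^2.
\]
Let $\lambda_1\le\dots\le\lambda_4$ be the eigenvalues of $\Hess f$. Then $Q(u)\ge\int W|u|^2$ with
\[
W=N^2\bigl(|df|^2-|Y|^2\bigr)+N\Bigl(\mathrm{div}\,Y+2\lambda_1-\sum\lambda_j\Bigr)-\sup|\Ric|.
\]

At a critical point of index $i$, the number $\sum|\lambda_j|+2\lambda_1-\sum\lambda_j$ equals $2\lambda_1$ if $i=0$, and $2(|\lambda_2|+\dots+|\lambda_i|)$ if $i\ge2$. In both cases it is positive. Near each critical point take normal coordinates diagonalizing the Hessian, and let $Y$ be $(1-\varepsilon)\sum|\lambda_j|x_j\partial_j$ times a cutoff with small support; elsewhere put $Y=0$. For small $\varepsilon$, the coefficient of $N$ in $W$ is positive at the critical points, and the coefficient of $N^2$ is positive at all other points. Hence $W\ge3$ for large $N$.

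In particular $W\ge2$ for all nearby metrics, so that $Q(u)\ge2\|u\|^2$. Also $Q(u)\ge\|\nabla u\|^2-C\|u\|^2$. A convex combination of these two inequalities gives~\eqref{Eq_Witten}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{Thm_Compact}}]
Let $g_0$ lie in the given conformal class, choose $h$ by Proposition~\ref{Prop_Witten}, and put $g=e^{-2h}g_0$. Metrics close to $g$ have the same form with $g_0$ slightly changed, so it is enough to treat $g$.

For a 1-form $\phi$ and $u=e^{-h}\phi$ we have $du+dh\wedge u=e^{-h}d\phi$. Moreover, $\phi$ is coclosed for $g$ if and only if $d^*u+u(\nabla h)=0$ for $g_0$. If $\phi$ is a $\Z/2$ harmonic 1-form, the left-hand side of~\eqref{Eq_Witten} vanishes, so $u=0$. This proves (i).

Let $(a,\phi)$ solve~\eqref{Eq_KW}. In the notation of Lemma~\ref{Lem_Energy},
\[
\langle F_a;u\rangle=2e^{-2h}\langle R+q,q\rangle\ge e^{-2h}\bigl(|q|^2-|R|^2\bigr).
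\]
Hence~\eqref{Eq_Witten} and Lemma~\ref{Lem_Energy} give
\[
\|\phi\|^2+\|\nabla_a\phi\|^2+\|q\|^2\le C\bigl(\|d_a\phi\|^2+\|R\|^2\bigr)=C\kappa(P).
\]
This also bounds $F_a=R+q$. Since $\langle F_a^+;\phi\rangle=2|q^+|^2\ge0$, Lemma~\ref{Lem_Sup} applies with $m=0$, and (ii) follows. Finally, $F_a^+=q^+$ is bounded in $L^\infty$, so (iii) follows from Proposition~\ref{Prop_Uhl}.
\end{proof}

\begin{remark}
The proof of (i) works in any dimension $n\ge3$, with $g=e^{-4h/(n-2)}g_0$. A closed simply connected manifold of dimension at least five has a handle decomposition without 1-handles. Hence each of its conformal classes contains a metric without $\Z/2$ harmonic 1-forms.
\end{remark}

\section{Blow up limits}\label{Sect_BlowUp}

From now on nothing is assumed about handles. The following estimate applies to arbitrary pairs, not only to solutions. The small coefficient $\varepsilon$ will be essential in the next section.

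\begin{proposition}\label{Prop_Sublinear}
Assume that $(X,g)$ has no $\Z/2$ harmonic 1-form. Then for each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $V$ and all $(A,b)$ of class $W^{1,p}$,
\[
\|b\|\le\varepsilon\|R^+(A,b)\|+C_\varepsilon\bigl(1+\|D_Ab\|\bigr).
\]
\end{proposition}
\begin{proof}
By~\eqref{Eq_Weitz} and~\eqref{Eq_Sign},
\[
\|\nabla_Ab\|^2+\|\mu(b)\|^2\le\|D_Ab\|^2+\|R^+\|^2+C\|b\|^2.
\]
Suppose that $(V_n,A_n,b_n)$ violates the claim with $C_\varepsilon=n$, and put $v_n=b_n/\|b_n\|$. Then $\|\nabla v_n\|$ is bounded, while $\|\mu(v_n)\|\to0$ and $\|Dv_n\|\to0$.

For $b\in T^*X\otimes V$ define the Gram tensor $\Gamma_{kl}=\Re\langle b_k,b_l\rangle$ and put $U(b)=\Gamma/|b|$. Then $\tr U=|b|$ and $\Gamma=(\tr U)U$. Since $U$ is a Lipschitz function of $b$, the tensors $U_n=U(v_n)$ are bounded in $W^{1,2}$. Passing to a subsequence, $U_n\to U$ weakly in $W^{1,2}$, in $L^2$, and almost everywhere, and $\mu(v_n)\to0$ almost everywhere. By Lemma~\ref{Lem_Zero}, $U=v\otimes v/|v|$ for a two-valued 1-form $v$, and $\|v\|=1$.

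To pass to the limit in the Dirac equation, consider
\[
\Omega_{jkl}:=\frac{1}{(1+\tr U)^3}\Bigl(\sum_m\Gamma_{lm}\nabla_j\Gamma_{km}-\tfrac12\Gamma_{kl}\nabla_j\tr\Gamma\Bigr).
\]
This has the form $B(U)\nabla U$ with $B$ bounded and continuous. Hence $\Omega(U_n)\to\Omega(U)$ weakly in $L^1$.

Consider a point where $b=v\otimes e$, with $v$ real and $|e|=1$. There $\nabla_j\Gamma_{km}=w_{jk}v_m+v_kw_{jm}$, where $w_{jk}=\Re\langle\nabla_jb_k,e\rangle$. So the bracket in the definition of $\Omega$ equals $|v|^2v_lw_{jk}$. It follows that in general
\[
\Omega_{jkl}(U(b))=\frac{|b|^2\Re\langle\nabla_jb_k,b_l\rangle}{(1+|b|)^3}+E(b)\nabla b,
\]
where $E$ is bounded, continuous, and zero on $\mu^{-1}(0)$. The same computation gives $\Omega_{jkl}(U)=(1+|v|)^{-3}|v|^2v_l\nabla_jv_k$ for the limit.

By dominated convergence $E(v_n)\to0$ in $L^2$, so $E(v_n)\nabla v_n\to0$ in $L^1$. Apply the symbol of $D$ to the indices $j,k$. The first summand above is then bounded by $C|Dv_n|$, and so tends to zero. Thus $d^*v=0=d^-v$ almost everywhere. By Lemma~\ref{Lem_TwoValued} also $d^+v=0$, which contradicts the assumption.
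\end{proof}

Let $X$ now be symplectic. For $k\ge0$ let $V_k$ be the rank $2$ bundle with $c_1(V_k)=c_1(X)$ and $c_2(V_k)=c_2(X)-k$. It is unique up to isomorphism.

\begin{corollary}\label{Cor_Bounds}
Assume that there is no $\Z/2$ harmonic 1-form. For pairs on the bundles $V_k$ satisfying $\sup|R^+|+\sup|D_Ab|\le m$, the quantities $k$, $\sup|b|$, $\sup|F_A^+|$, and $\|F_A\|$ are bounded in terms of $m$. Proposition~\ref{Prop_Uhl} applies to any sequence of such pairs on $V_k$. The limit lives on $V_{k'}$ with $k'\ge k$, and one can take $S=\varnothing$ if $k'=k$.
\end{corollary}
\begin{proof}
By~\eqref{Eq_Sign}, $\langle F_A^+;b\rangle\ge-\frac14|R^+|^2$. So Proposition~\ref{Prop_Sublinear} and Lemma~\ref{Lem_Sup} bound $\sup|b|$, and hence $\sup|F_A^+|$. The remaining bounds and the inequality $k'\ge k$ follow from
\[
\|F_A^-\|^2-\|F_A^+\|^2=8\pi^2c_2(V)-4\pi^2c_1(V)^2,
\]
since $c_1$ is determined by its restriction to $X\setminus S$.
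\end{proof}

\section{The canonical monopole}\label{Sect_Canonical}

Let $(X,\omega,g)$ be as in Theorem~\ref{Thm_Exist}, and assume that $g$ has no $\Z/2$ harmonic 1-form. In this section norms refer to the compatible metric $g_0$ conformal to $g$. Let $J$ be the corresponding almost complex structure, put $T=(TX,J)$, and fix a unitary connection $B$ on $T$.

Let $V$ be any rank $2$ bundle with $c_1(V)=c_1(T)$, and put $H=\Hom_\C(T,V)$. Split $\Psi\in T^*X\otimes V$ into its complex linear part $\alpha$ and its antilinear part $\beta$. This is the usual identification of Clifford modules
\[
T^*X\otimes V\cong(\Lambda^{0,0}\oplus\Lambda^{0,2})\otimes H.
\]
Equip $H$ with the connection induced by $A$ and $B$, and put $\cD_A=\sqrt2(\bar\partial+\bar\partial^*)$. Comparing symbols, we obtain
\[
D_A=L(\cD_A+Z),
\]
where $L$ is a bundle isomorphism and $Z$ has order zero. Both act on the form indices only and are independent of $(V,A)$.

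Fix a unitary connection on $\Lambda^{0,2}$, and let $\nabla$ be the resulting connection, which preserves the splitting $\Psi=(\alpha,\beta)$. Since $d\omega=0$, one has the standard identities~\cite{Don}
\begin{align*}
2\|\bar\partial\alpha\|^2&=\|\nabla\alpha\|^2-\int\langle i\Lambda F_H\alpha,\alpha\rangle,\\
2\|\bar\partial^*\beta\|^2&=\|\nabla\beta\|^2+\int\langle i\Lambda F_H\beta,\beta\rangle+O\bigl(\|\beta\|^2+\|\beta\|\|\nabla\beta\|\bigr),\\
\bar\partial\bar\partial\alpha&=F_H^{0,2}\alpha+O(|\nabla\alpha|).
\end{align*}
As $F_H\alpha=F_A\alpha-\alpha F_B$, they combine to
\begin{equation}\label{Eq_Taubes}
\|\cD_A\Psi\|^2=\|\nabla\Psi\|^2+\int\bigl\langle c(F_A^+)\Psi-c'(F_B^+)\Psi,\Psi\bigr\rangle+O\bigl(\|\beta\|^2+\|\beta\|\|\nabla\Psi\|\bigr).
\end{equation}
Here $c$ and $c'$ denote Clifford multiplication combined with composition on the left and on the right respectively. Both give self-adjoint operators. The term containing $F_A$ depends only on the symbol of the operator, so~\eqref{Eq_Weitz} shows that
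\[
\langle c(\Theta)\Psi,\Psi\rangle=-2\langle\Theta,\mu(\Psi)\rangle\qquad\text{for }\Theta\in\Lambda^+\otimes\fu(V).
\]

Let $\cV=\{(\alpha,0)\mid\alpha\text{ is unitary}\}$, and let $\varrho=\varrho(\Psi)$ be the fibrewise distance to $\cV$. Since $\cV$ is parallel, $|d\varrho|\le|\nabla\Psi|$. By Lemma~\ref{Lem_Vacuum}, $\mu$ equals $\mu_0:=-i\omega$ on $\cV$, and $\nu:=\mu(\Psi)-\mu_0$ satisfies
\begin{equation}\label{Eq_Gap}
|\nu|\ge c_0\min(\varrho,1).
\end{equation}
Choose $\varrho_0<1$ so small that on $\{\varrho\le\varrho_0\}$ the function $\varrho^2$ is smooth and $\alpha$ is invertible. Let $\chi=\chi(\varrho)$ be a cutoff equal to $1$ for $\varrho\le\varrho_0/2$ and to $0$ for $\varrho\ge\varrho_0$.

For $r\ge1$ write $b=\sqrt r\,\Psi$ and consider the equations
\begin{equation}\label{Eq_Large}
R^+(A,b)=\eta_r(b):=-3ir\omega+\chi\,\alpha F_B^+\alpha^*,\qquad D_Ab=\zeta_r(b):=\chi LZb.
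\end{equation}
Note that $|\eta_r|\le Cr$ and $|\zeta_r|\le C\sqrt r$. Equations~\eqref{Eq_Large} state the vanishing of
\[
\fr_1:=\cD_A\Psi+(1-\chi)Z\Psi\qquad\text{and}\qquad\fr_2:=F_A^++r(\nu+\tr\nu)-\chi\,\alpha F_B^+\alpha^*.
\]
Thus $(V,A,\Psi)=(T,B,\mathrm{id})$ is a solution, which I call canonical.

\begin{proposition}\label{Prop_Canonical}
For large $r$, every solution of~\eqref{Eq_Large} on any $V$ with $c_1(V)=c_1(T)$ is isomorphic to the canonical one. The kernel of the linearization at this solution consists of infinitesimal gauge transformations.
\end{proposition}
\begin{proof}
Constants below are independent of $r$, $V$, $A$, and $\Psi$. I claim first that every pair satisfies
\begin{equation}\label{Eq_Main}
\mathcal E:=\|\nabla\Psi\|^2+r\|\nu\|^2\le C\bigl(\|\varrho\|^2+\|\fr_1\|^2+\|\fr_2\|^2\bigr).
\end{equation}
Since $\omega$ is closed and $c_1(V)=c_1(T)$, we have $\int\langle F_A^+,\mu_0\rangle=\int\langle F_B^+,\mu_0\rangle$. Hence the curvature integral in~\eqref{Eq_Taubes} equals
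\[
2r\bigl(\|\nu\|^2+\|\tr\nu\|^2\bigr)-2\int\langle\fr_2,\nu\rangle+\int\Xi,
\]
where
\[
\Xi=-2\chi\langle\alpha F_B^+\alpha^*,\nu\rangle-2\langle F_B^+,\mu_0\rangle-\langle c'(F_B^+)\Psi,\Psi\rangle.
\]

Let me show that $|\Xi|\le C\varrho^2$. For $\varrho\ge\varrho_0/2$ this holds because $|\Xi|\le C(1+|\Psi|^2)$. Otherwise let $\Psi_0=(u,0)$ be the nearest point of $\cV$, and put $\Theta=uF_B^+u^*$. Then $c'(F_B^+)\Psi_0=c(\Theta)\Psi_0$. By self-adjointness, the two quadratic forms agree to first order at $\Psi_0$:
\[
\langle c'(F_B^+)\Psi,\Psi\rangle=\langle c(\Theta)\Psi,\Psi\rangle+O(\varrho^2)=-2\langle\Theta,\nu\rangle-2\langle F_B^+,\mu_0\rangle+O(\varrho^2).
\]
Therefore $\Xi=-2\langle\alpha F_B^+\alpha^*-\Theta,\nu\rangle+O(\varrho^2)=O(\varrho^2)$. Since $|\beta|\le\varrho$ and $|(1-\chi)Z\Psi|\le C\varrho$, inequality~\eqref{Eq_Main} now follows from~\eqref{Eq_Taubes}.

Let $(A,\Psi)$ be a solution and put $X_1=\{\varrho>1\}$. By~\eqref{Eq_Gap} and~\eqref{Eq_Main},
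\[
\vol(X_1)\le\frac{C\mathcal E}{r}\le\frac{C}{r}\bigl(1+\|\Psi\|^2\bigr)=C\Bigl(\frac1r+\frac{\|b\|^2}{r^2}\Bigr).
\]
Proposition~\ref{Prop_Sublinear} gives $\|b\|\le C\varepsilon r+C'_\varepsilon\sqrt r$ for every $\varepsilon>0$. Hence $\vol(X_1)\to0$ as $r\to\infty$, uniformly over all solutions.

The function $(\varrho-1)_+$ vanishes outside $X_1$. So for large $r$ the H\"older and Sobolev inequalities give $\|(\varrho-1)_+\|^2\le C\vol(X_1)^{1/2}\|\nabla\Psi\|^2$. Together with~\eqref{Eq_Gap} and~\eqref{Eq_Main} this yields
\[
\mathcal E\le C\|\varrho\|^2\le C\bigl(r^{-1}+\vol(X_1)^{1/2}\bigr)\mathcal E.
\]
Thus $\mathcal E=0$ for large $r$. Then $\beta=0$ and $\alpha\colon T\to V$ is a parallel unitary isomorphism, which proves the first claim.

For pairs with $\varrho\le1$ everywhere we have $\|\varrho\|^2\le C\mathcal E/r$. So for large $r$ the term $\|\varrho\|^2$ can be dropped from~\eqref{Eq_Main}. Let $(\dot A,\dot\Psi)$ lie in the kernel of the linearization. Along $(B+s\dot A,\mathrm{id}+s\dot\Psi)$ we have $\|\fr_i\|=O(s^2)$. Hence $\|\nabla\Psi\|$ and $\|\varrho\|$ are $O(s^2)$. The second estimate means that $\dot\Psi=\xi$ is a section of $\fu(T)$, and the first then reads $\dot A=-\nabla\xi$.
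\end{proof}

\section{Existence of monopoles}\label{Sect_Existence}

It remains to deform~\eqref{Eq_Large} to~\eqref{Eq_Mon}. For transversality I use holonomy perturbations in the spirit of~\cite{Kro}, since they are compatible with Proposition~\ref{Prop_Uhl}. Pairs are of class $W^{1,p}$, and gauge transformations are of class $W^{2,p}$.

Consider pairs $(\gamma,\xi)$ consisting of an isotopy $\gamma_s$ of $X$, $s\in[0,1]$, with $\gamma_0=\mathrm{id}$, and a complex vector field $\xi$. Choose a $C^1$-dense sequence $(\gamma^j,\xi^j)$ of such pairs. Let $\tilde s_j(x)\in V_x$ be the parallel transport of $b(\xi^j)$ from $\gamma^j_1(x)$ back to $x$ along $s\mapsto\gamma^j_s(x)$, and put
\[
s_j=\tilde s_j/(1+|\tilde s_j|^2)^{1/2}.
\]
The map $(A,b)\mapsto s_j$ is gauge equivariant and smooth in the $C^0$-topologies. Its first three derivatives are bounded by $C_j(1+\sup|b|)^3$ for some $C_j\ge1$.

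Let $\Pi$ be the separable Banach space of families $\tau_{ij}\in C^0(\Lambda^+)$ and $\pi_j\in C^0((\Lambda^0\oplus\Lambda^-)\otimes\C)$ with finite norm $\sum C_iC_j\sup|\tau_{ij}|+\sum C_j\sup|\pi_j|$. An element $\fp\in\Pi$ defines
\[
\fp_1(A,b)=\sum\tau_{ij}\,(s_is_j^*-s_js_i^*)\qquad\text{and}\qquad\fp_2(A,b)=\sum\pi_j\,s_j.
\]
These are $C^2$-maps from $W^{1,p}$ to $L^p$ with compact derivatives, and they are bounded pointwise by $C\|\fp\|$.

By density, the real span of the vectors $s_j(x)$ is the fibre at $x$ of the smallest parallel complex subbundle $V'\subset V$ containing the values of $b$. Call $(A,b)$ \emph{irreducible} if $V'=V$. In that case the stabilizer is trivial. Moreover, a partition of unity shows that $\fp\mapsto(\fp_1,\fp_2)$ then has dense image in $L^p$.

\begin{proof}[\textbf{Proof of Theorem~\ref{Thm_Exist}}]
Assume that both alternatives fail. By Corollary~\ref{Cor_Bounds} there is $\delta\in(0,1)$ such that no pair on any $V_k$ satisfies
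\begin{equation}\label{Eq_Delta}
\sup|R^+|+\sup|D_Ab|\le\delta.
\end{equation}
Indeed, otherwise a limit of such pairs would solve~\eqref{Eq_Mon}, and it would be smooth in a suitable gauge.

Let $\mathcal H^+$ be the space of self-dual harmonic forms; it contains $\omega$. Fix $r$ as in Proposition~\ref{Prop_Canonical}, such that $\frac{3r}{2\pi}\omega$ avoids the projection of $\frac12H^2(X;\Z)$ to $\mathcal H^+$, which is a countable set. For $t\in[0,1]$ consider
\begin{equation}\label{Eq_Family}
\begin{aligned}
R^+(A,b)&=t\,\eta_r(b)+\vartheta_t+(1-t)\,\fp_1(A,b),\\
D_Ab&=t\,\zeta_r(b)+(1-t)\,\fp_2(A,b).
\end{aligned}
\end{equation}
Here $\vartheta_t$ is a smooth path in $i\mathcal H^+$ with $\vartheta_1=0$ and $\sup|\vartheta_t|\le\delta/2$, and $\fp$ is so small that $\sup|\fp_1|+\sup|\fp_2|\le\delta/2$. Let $\cM_k$ be the space of gauge classes of solutions $(t,A,b)$ on $V_k$.

By~\eqref{Eq_Delta} there are no solutions at $t=0$. At $t=1$ there is only the canonical solution, which lies in $\cM_0$. The right-hand sides of~\eqref{Eq_Family} are bounded independently of $\vartheta$ and $\fp$, so Corollary~\ref{Cor_Bounds} gives a uniform bound on $\|F_A\|$.

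\emph{Reducible solutions.} Suppose that a solution has $V'\neq V$, and write $V=V'\oplus V''$. Then $\alpha$ is nowhere invertible, so $\chi=0$. Put $\theta_t=-3irt\omega+\vartheta_t$. If $V'=0$, then $\tr F_A^+=2\theta_t$. If $V'$ is a line bundle, the curvatures $F'$ and $F''$ of the summands satisfy
\[
(F')^++2\tr\mu(b)=\theta_t+(1-t)\tr\fp_1,\qquad (F'')^++\tr\mu(b)=\theta_t.
\]
Hence $(2F''-F')^+=\theta_t-(1-t)\tr\fp_1$.

In both cases, $\frac i{2\pi}\theta_t$ lies within $C\|\fp\|$ of the projection to $\mathcal H^+$ of a class in $\frac12H^2(X;\Z)$. By the bound on $\|F_A\|$, these projections belong to a finite set independent of $\vartheta$ and $\fp$. Since $b^+\ge2$, and by the choice of $r$, we can choose $\vartheta$ so that the path $\frac i{2\pi}\theta_t$ misses this set. Then all solutions are irreducible for sufficiently small $\fp$.

\emph{Dimensions.} For fixed $t$, the linearization of~\eqref{Eq_Family} together with gauge fixing is a compact perturbation of the sum of $D_A$ and the operator $(d_A^*,d_A^+)$ on $\Omega^1(\fu(V_k))$. Write $c_i=c_i(X)$ and $\mathrm{td}=\frac12(1-b_1+b^+)$. The real indices of these two operators are
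\begin{align*}
\operatorname{ind}D_A&=2\int_X\mathrm{ch}(T^*\otimes V_k)\,\mathrm{Td}(X)=8\,\mathrm{td}+2c_1^2-8c_2+4k,\\
\operatorname{ind}(d_A^*,d_A^+)&=8(c_2-k)-2c_1^2-8\,\mathrm{td}.
\end{align*}
Their sum is $-4k$.

For $t<1$, the derivative of~\eqref{Eq_Family} with respect to $\fp$ has dense image at every irreducible pair. So by the Sard--Smale theorem we can choose $\fp$ such that the part of each $\cM_k$ over $(0,1)$ is a manifold of dimension $1-4k$. In particular, $\cM_k=\varnothing$ for $k\ge1$. By Proposition~\ref{Prop_Canonical} and the vanishing of the index, the canonical solution is regular. Hence $\cM_0$ is a one-dimensional manifold with exactly one boundary point.

\emph{Compactness.} Take a sequence in $\cM_0$. By Corollary~\ref{Cor_Bounds}, a subsequence converges away from a finite set $S$ to a pair on some $V_k$, and we may assume that the parameters $t$ converge. For each $j$, the points $x$ whose path $s\mapsto\gamma_s^j(x)$ meets $S$ form finitely many curves. At all other points $s_j(x)$ converges to the corresponding vector for the limit pair. Thus the right-hand sides of~\eqref{Eq_Family} converge almost everywhere, and the limit is a point of $\cM_k$. It follows that $k=0$. So we may take $S=\varnothing$, and the convergence is strong.

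We have shown that $\cM_0$ is a compact one-manifold with a single boundary point, which is impossible.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{Cor_Exist}}]
Apply Theorem~\ref{Thm_Compact} to the conformal class of a compatible metric. Then Theorem~\ref{Thm_Exist} yields a monopole, and Lemma~\ref{Lem_Real} turns it into a solution of~\eqref{Eq_KW} obeying the upper bound on $\kappa$. If $b=0$, then $\tr F_A^+=0$, so $c_1(X)\cdot[\omega]=0$, contrary to the assumption. Hence $\phi\ne0$, and $\kappa>0$ by Theorem~\ref{Thm_Compact}(ii).
\end{proof}

\appendix
\section{Two level sets of $\mu$}

This appendix contains the pointwise facts used in Sections~\ref{Sect_BlowUp} and~\ref{Sect_Canonical}.

\begin{lem}\label{Lem_Zero}
One has $\mu(b)=0$ if and only if $b=v\otimes e$ for a real covector $v$ and a unit vector $e\in V$.
\end{lem}
\begin{proof}
Put $q=b\wedge b^*$. The graded cyclicity of the trace gives $\tr(q\wedge q)+\tr q\wedge\tr q=0$, that is,
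\[
|q^+|^2+|\tr q^+|^2=|q^-|^2+|\tr q^-|^2.
\]
So $\mu(b)=0$ is equivalent to $q=0$, which means $b_jb_k^*=b_kb_j^*$ for all $j,k$. If $b_j\ne0$, this says that each $b_k$ is a real multiple of $b_j$.
\end{proof}

\begin{lem}\label{Lem_Vacuum}
One has $\mu=-i\omega$ on $\cV$, and~\eqref{Eq_Gap} holds.
\end{lem}
\begin{proof}
In a unitary coframe write $\Psi=\sum x_j\,dz_j+y_j\,d\bar z_j$ with $x_j,y_j\in V$. Form the $2\times2$ matrices $x=(x_1,x_2)$ and $y=(y_2,-y_1)$. Then $x$ represents $\alpha$, and
\[
\mu(\Psi)=-i\omega\,(xx^*-yy^*)+xy^*\,dz_1\wedge dz_2-yx^*\,d\bar z_1\wedge d\bar z_2.
\]
This gives the first claim.

If $|\nu|$ is small, then $xx^*\ge1-C|\nu|\ge\frac14$, so $x^{-1}$ is bounded. From $|xy^*|\le C|\nu|$ we obtain $|y|\le C|\nu|$, and then $|xx^*-1|\le C|\nu|$. The polar decomposition of $x$ now yields $\varrho\le C|\nu|$. If $|\nu|$ is not small, \eqref{Eq_Gap} is trivial.
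\end{proof}

\end{document}
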